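\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rsa}{\rightsquigarrow}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}
\title{The contact process on transitive graphs of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The contact process on $\Z^d$ has a single phase transition and dies out at the critical point. The proofs of these facts, due to Bezuidenhout and Grimmett, use the reflection symmetries of the lattice. We prove both facts for every transitive graph of polynomial growth. We also show that a surviving infection reaches equilibrium in a linearly growing ball, and we obtain the complete convergence theorem. Extinction at the critical point is proved more generally for transitive graphs with a height function, which include all Cayley graphs of infinite solvable groups and all nonunimodular transitive graphs. In place of reflections we use a method for steering infection paths that was introduced by Mountford, Barrios Pantoja and Valesin for the multitype contact process.
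\end{abstract}

\section{Introduction}

The \emph{contact process}, introduced by Harris \cite{harris}, is a model for an infection spreading on a graph. Let $G=(V,E)$ be a \emph{transitive graph}, by which we mean an infinite, connected, locally finite graph whose automorphism group $\Aut(G)$ acts transitively on $V$. The contact process on $G$ with rate $\lambda>0$ is the Markov process $(\xi_t)_{t\ge0}$ on subsets of $V$ with pregenerator
\[
\mathcal Lf(\xi)=\sum_{x\in\xi}\big(f(\xi\setminus\{x\})-f(\xi)\big)+\lambda\sum_{x\in\xi}\;\sum_{y\sim x}\big(f(\xi\cup\{y\})-f(\xi)\big).
\]
The vertices in $\xi_t$ are called infected. Each of them recovers at rate 1 and infects each neighbor at rate $\lambda$. We refer to \cite{lig99} for background.

Fix a vertex $o$, and write $d$ for the graph distance and $B_x(r)$ for the closed ball of radius $r$ around $x$. Let $\xi^A_t$ be the process started from $A$ and let $\tau^A$ be its extinction time. All these processes are built from the same graphical construction, and we write $x$ for $\{x\}$ in superscripts. Put $\theta=\theta(\lambda)=\P[\tau^o=\infty]$. The law of $\xi^V_t$ converges to the \emph{upper stationary distribution} $\bar\nu$, under which each vertex is infected with probability $\theta$. The thresholds for global and local survival are
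\[
\lambda_c=\inf\{\lambda:\theta(\lambda)>0\},\qquad
\lambda_{\rm loc}=\inf\{\lambda:\P[o\in\xi^o_t\text{ for arbitrarily large }t]>0\}.
\]
They satisfy $0<\lambda_c\le\lambda_{\rm loc}<\infty$.

On $\Z^d$, Bezuidenhout and Grimmett \cite{bg} proved that $\theta(\lambda_c)=0$, that $\lambda_c=\lambda_{\rm loc}$, and that the complete convergence theorem holds. Bezuidenhout and Gray \cite{bgray} extended the first statement to translation invariant, finite range attractive systems on $\Z^d$. On regular trees of degree at least three there is an intermediate phase, that is, $\lambda_c<\lambda_{\rm loc}$ \cite{pemantle,lig96,stacey}. Extinction at $\lambda_c$ is known on these trees \cite{pemantle,msz} and, by work of Swart \cite{swart}, on Cayley graphs of nonamenable groups. For general transitive graphs one expects that the critical process always dies out, and that there is no intermediate phase if the graph is amenable; see \cite{lyons,swart} for discussions of the contact process in this generality. To our knowledge, both questions have been open already for Cayley graphs of nilpotent groups such as the discrete Heisenberg group. Contreras, Martineau and Tassion \cite{cmt} developed a supercritical theory for Bernoulli percolation on such graphs, but it concerns unoriented paths.

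We answer both questions for graphs of \emph{polynomial growth}, that is, graphs with $\#B_o(r)\le Cr^D$ for some $C,D$ and all $r\ge1$.

\begin{theorem}\label{thm:main}
Let $G$ be a transitive graph of polynomial growth.
\begin{enumerate}
\item The critical contact process dies out: $\theta(\lambda_c)=0$.
\item For every $\lambda>\lambda_c$ there is $\alpha>0$ with the following property. For every $A\subseteq V$, almost surely on $\{\tau^A=\infty\}$,
\[
\xi^A_t\cap B_o(\alpha t)=\xi^V_t\cap B_o(\alpha t)\quad\text{for all sufficiently large }t.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:cc}
Let $G$ be a transitive graph of polynomial growth. For every $\lambda>0$ and $A\subseteq V$,
\[
\xi^A_t\xrightarrow[(d)]{t\to\infty}\P[\tau^A<\infty]\cdot\delta_\varnothing+\P[\tau^A=\infty]\cdot\bar\nu .
\]
Consequently $\lambda_{\rm loc}=\lambda_c$, and every stationary distribution is a convex combination of $\delta_\varnothing$ and $\bar\nu$.
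\end{theorem}

Extinction at $\lambda_c$ requires much less than polynomial growth. Adapting terminology of Grimmett and Li \cite{gl}, we call $\pi:V\to\R$ a \emph{height function} if it is unbounded and there is a group $\Gamma\le\Aut(G)$, with finitely many orbits on $V$, such that
\[
\pi(\gamma x)-\pi(\gamma y)=\pi(x)-\pi(y)\qquad\text{for all }\gamma\in\Gamma,\ x,y\in V.
\]

\begin{theorem}\label{thm:crit}
Let $G$ be a transitive graph with a height function. Then $\theta(\lambda_c)=0$. Moreover, for every $\lambda>\lambda_c$ there are $c,C>0$ such that
\begin{equation}\label{eq:tail}
\P[t<\tau^o<\infty]\le Ce^{-ct},\qquad t\ge0.
\end{equation}
\end{theorem}

A Cayley graph has a height function whenever some finite index subgroup $\Gamma$ of the group admits a homomorphism $\chi$ onto $\Z$: put $\pi(\gamma g_i)=\chi(\gamma)$, where the $g_i$ are coset representatives. This covers all infinite, finitely generated, virtually solvable groups, for instance the lamplighter group. Products of a transitive graph with $\Z$ have a height function. So do nonunimodular transitive graphs, where one can take the logarithm of the modular function. We do not settle the two questions for all transitive graphs.

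The proof in \cite{bg} uses reflections of $\Z^d$ to send the infection in a prescribed direction. A general Cayley graph has no such symmetries. We replace them with the idea by which Mountford, Barrios Pantoja and Valesin \cite{mbv} proved survival of the stronger type in the multitype contact process on $\Z^d$. An infinite infection path is cut at renewal points into independent steps. When the infection bifurcates into two distant branches, trying a chosen branch first gives the step a drift, and these choices steer the path. In \cite{mbv} the Bezuidenhout--Grimmett theory is an input to this construction. Here we use the construction to obtain that theory.

Three further arguments are needed. First, the steps must have exponential tails. This is \eqref{eq:tail}, which we prove by a block construction that only controls the height of the infection. Second, the steps do not commute, so we steer in the scaling limit of a nilpotent group and correct the errors on successively smaller scales. Third, the unsteered path may have a drift that the steering cannot cancel. We therefore do not try to bring it back to its starting point. Instead, we steer a forward path and a backward path to a common distant target.

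The results depend on each other as follows:
\[
\text{Theorem \ref{thm:crit}}\longrightarrow\text{Proposition \ref{prop:step}}\longrightarrow\text{Proposition \ref{prop:target}}\longrightarrow\text{Theorems \ref{thm:main} and \ref{thm:cc}}.
\]
We prove these implications from right to left.
\begin{itemize}
\item Section \ref{s:prelim} collects the facts we use about the process and about the graph.
\item Section \ref{s:proofs} states Proposition \ref{prop:target} and deduces Theorems \ref{thm:main} and \ref{thm:cc}.
\item Section \ref{s:steer} states Proposition \ref{prop:step} and deduces Proposition \ref{prop:target}.
\item Section \ref{s:renewal} proves Theorem \ref{thm:crit} and then Proposition \ref{prop:step}.
\item The Appendix proves a law of large numbers used in Section \ref{s:steer}.
\end{itemize}
Positive constants $c,C$ may depend on $G$, on $\lambda$ and on objects already fixed, and may change from line to line.

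\section{Preliminaries on the contact process and on graphs of polynomial growth}\label{s:prelim}

\subsection{Contact process}

In this subsection $G$ is any transitive graph. A \emph{Harris system} consists of independent Poisson processes of \emph{death marks}, with rate 1 at each vertex, and of \emph{arrows}, with rate $\lambda$ on each oriented edge. Let $(\cF_t)$ be its filtration. An \emph{infection path} moves forward in time, avoids death marks and may jump along arrows. We write $(x,s)\rsa(y,t)$ if such a path joins the two points, and use the same notation for sets of points. We write $(x,s)\rsa\infty$ if $(x,s)\rsa V\times\{t\}$ for all $t\ge s$. Then $\xi^A_t=\{y:A\times\{0\}\rsa(y,t)\}$.

We use three standard facts; see \cite[Chapter I.1]{lig99}. The first is \emph{duality}: reversing time and arrows shows that $\{x:(x,s)\rsa(y,s+t)\}$ has the law of $\xi^y_t$. The second is the \emph{FKG inequality} for events that are increasing in the arrows and decreasing in the death marks. The third is a bound on the speed. There is $\kappa\ge1$ such that
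\begin{equation}\label{eq:speed}
M(x,s):=\sup\{d(x,y)-\kappa(t-s):(x,s)\rsa(y,t)\}\quad\text{satisfies}\quad\P[M(x,s)\ge n]\le Ce^{-n}.
\end{equation}
Indeed, the probability of reaching distance $m$ by time $j$ is at most $(\lambda\deg(o)j)^m/m!$, which is at most $e^{-m}$ for $m\ge e^2\lambda\deg(o)j$, and one sums over integers $j$.

We say that $(x,t)$ \emph{fills radius $R$} if it is joined to every point of $B_x(R)\times\{t+1\}$ by infection paths inside $B_x(R)$. This event has a probability $p_R>0$ that does not depend on $(x,t)$. Put $q(r)=\P[\tau^{B_o(r)}<\infty]$.

\begin{lemma}\label{lem:balls}
Assume $\theta>0$.
\begin{enumerate}
\item[(a)] $q(r)\to0$ as $r\to\infty$.
\item[(b)] For every $A$, almost surely on $\{\tau^A=\infty\}$, some $x\in A$ has $\tau^x=\infty$.
\item[(c)] For finite $A$ and every $R$, $\P[\xi^A_s\text{ contains a ball of radius }R]\to\P[\tau^A=\infty]$ as $s\to\infty$.
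\end{enumerate}
\end{lemma}

\begin{proof}
The event that $\tau^x=\infty$ for some $x$ is invariant under $\Aut(G)$ and has positive probability. By ergodicity it has probability one, which gives (a). Part (b) is clear for finite $A$. If $A$ is infinite, then almost surely $(x,0)$ fills radius $r$ for some $x\in A$, and the first such $x$ in a fixed enumeration has $\tau^x=\infty$ with probability at least $1-q(r)$. Now let $r\to\infty$. For (c), recall that $\#\xi^A_s\to\infty$ almost surely on $\{\tau^A=\infty\}$, because sets of bounded size die out with probability bounded below. A large set $\xi^A_{s-1}$ contains many vertices at mutual distance greater than $2R$, and these fill radius $R$ independently.
\end{proof}

\subsection{Graphs of polynomial growth}\label{ss:poly}

Now let $G$ have polynomial growth. By Trofimov's extension \cite{trofimov} of Gromov's theorem \cite{gromov}, there is an $\Aut(G)$-invariant partition of $V$ into finite blocks on which $\Aut(G)$ induces a finitely generated, virtually nilpotent group with finite stabilizers. Let $N$ be a torsion-free nilpotent subgroup of finite index in this group, and let $\Gamma$ be its preimage in $\Aut(G)$. Then $\Gamma$ has finitely many orbits on $V$, and $N$ acts freely on the blocks. Choose one block from each $N$-orbit, including the block of $o$. Let $\rho(x)$ be the element of $N$ that carries a chosen block to the block of $x$. The map $\rho:V\to N$ is onto, is a quasi-isometry by the \v Svarc--Milnor lemma, and satisfies
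\begin{equation}\label{eq:equiv}
\rho(\gamma x)=\rho(\gamma o)\cdot\rho(x),\qquad\gamma\in\Gamma,\ x\in V.
\end{equation}

The following facts are classical; see \cite{guivarch,pansu,breuillard}. The group $N$ is a cocompact discrete subgroup of a simply connected nilpotent Lie group. We identify the latter with its Lie algebra $\n$. The product $a\cdot b$ is then given by the Baker--Campbell--Hausdorff formula, and $a^{-1}=-a$. Write $\n=\n_1\oplus\dots\oplus\n_k$, where $\n_i\oplus\dots\oplus\n_k$ is the $i$th term of the lower central series. Fix norms on the summands and, for $a=a_1+\dots+a_k$ and $L>0$, put
\[
\bar a=a_1,\qquad\|a\|=\max_i\|a_i\|,\qquad|a|=\max_i\|a_i\|^{1/i},\qquad\Delta_La=\sum_iL^ia_i .
\]
We have $\overline{a\cdot b}=\bar a+\bar b$ and $|\Delta_La|=L|a|$. Word length in $N$ is comparable to $|\cdot|$, so
\begin{equation}\label{eq:qi}
c\,d(x,y)-C\le|\rho(x)^{-1}\cdot\rho(y)|\le C\,d(x,y)+C .
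\end{equation}

For $L\ge1$ define $[a,b]_L=\Delta_{1/L}[\Delta_La,\Delta_Lb]$ and the associated product $a\cdot_Lb=\Delta_{1/L}(\Delta_La\cdot\Delta_Lb)$. These are polynomial maps of bounded degree, whose coefficients are bounded in $L$ and converge as $L\to\infty$. The limiting product, denoted $a*b$, makes $\n$ a Lie group. The maps $\Delta_L$ are automorphisms of this group, its one-parameter subgroups are the lines $t\mapsto ta$, and its Lie algebra is generated by $\n_1$.

We use the same notation in space-time. Thus $\g=\n\times\R$ is the direct product, its first layer is $\g_1=\n_1\times\R$, and $\Delta_L(a,t)=(\Delta_La,Lt)$.

Since $N$ is infinite and cocompact, $\n_1\ne\{0\}$ and the vectors $\bar a$, $a\in N$, span $\n_1$. Hence, by \eqref{eq:equiv},
\begin{equation}\label{eq:height}
x\mapsto\chi\big(\overline{\rho(x)}\big)\text{ is a height function for every nonzero linear }\chi:\n_1\to\R .
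\end{equation}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:cc}}\label{s:proofs}

By \eqref{eq:height}, the first part of Theorem \ref{thm:main} is a special case of Theorem \ref{thm:crit}. If $\theta=0$, then $\bar\nu=\delta_\varnothing$ and the convergence in Theorem \ref{thm:cc} follows from $\xi^A_t\subseteq\xi^V_t$. \emph{In this section and the next we therefore assume that $G$ has polynomial growth and that $\theta>0$.}

The key result says that there is a ball of linear size in which a surviving infection comes close to any given vertex. We will not need to know where this ball is.

\begin{proposition}\label{prop:target}
There are $\beta\in(0,1)$ and $c,C>0$ with the following property. For every $x\in V$ and $t\ge1$ there is a vertex $z=z(x,t)$ such that, for all $x'\in B_x(\beta t)$, $z'\in B_z(\beta t)$ and $0\le\ell\le t$,
\[
\P\big[\xi^{x'}_t\ne\varnothing,\ \xi^{x'}_t\cap B_{z'}(\ell)=\varnothing\big]\le Ce^{-c\ell}.
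\]
\end{proposition}

This is proved in Section \ref{s:steer}. We combine it with duality twice.

\begin{lemma}\label{lem:point}
There is $c_0>0$ such that, for all large $s$ and all $x,y$ with $d(x,y)\le\beta s/3$,
\[
\P\big[(x,0)\rsa(y,s)\text{ by a path inside }B_x(2\kappa s)\big]\ge c_0 .
\]
\end{lemma}

\begin{proof}
Write $s=2t+1$ and $z=z(x,t)$, and note that $y\in B_x(\beta t)$. Fix $\ell$ so that the bound in Proposition \ref{prop:target} is less than $\theta/2$. For $t\ge\ell$, the proposition and duality show that each of the events
\[
\{(x,0)\rsa B_z(\ell)\times\{t\}\},\qquad\{B_z(\ell)\times\{t+1\}\rsa(y,s)\}
\]
has probability at least $\theta/2$. They are independent of each other and of the Harris system during $(t,t+1]$. If both occur and a chosen vertex of $\xi^x_t\cap B_z(\ell)$ fills radius $2\ell$ from time $t$, then $(x,0)\rsa(y,s)$. So this connection has probability at least $p_{2\ell}\theta^2/4$. By \eqref{eq:speed}, the restriction to $B_x(2\kappa s)$ costs at most $Ce^{-\kappa s}$.
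\end{proof}

\begin{lemma}\label{lem:couple}
For all $u\ge0$ and all $x,y$ with $d(x,y)\le\beta u/3$,
\[
\P\big[\xi^x_u\ne\varnothing,\ y\in\xi^V_u\setminus\xi^x_u\big]\le Ce^{-c\sqrt u}.
\]
\end{lemma}

\begin{proof}
We may assume that $u$ is large. Put $s=\sqrt u$, $t=(u-s)/2$, $\ell=\beta s/6$ and $z=z(x,t)$. Then $y\in B_x(\beta t)$. Along a geodesic from $z$, choose $z_1,\dots,z_n\in B_z(\beta t)$ at mutual distance greater than $2\ell+4\kappa s$, with $n=\lfloor c\sqrt u\rfloor$. Let
\[
F=\xi^x_t,\qquad F'=\{y':(y',t+s)\rsa(y,u)\}.
\]
On the event in the statement, both sets are nonempty. The set $F'$ has the law of $\xi^y_t$. By Proposition \ref{prop:target}, the probability that one of $F,F'$ is nonempty and misses some $B_{z_i}(\ell)$ is at most $2nCe^{-c\ell}$.

Condition on $F$ and $F'$, and suppose there are $x_i\in F\cap B_{z_i}(\ell)$ and $y_i\in F'\cap B_{z_i}(\ell)$ for every $i$. The conditioning does not affect the Harris system during $(t,t+s]$. We have $d(x_i,y_i)\le\beta s/3$, and the balls $B_{x_i}(2\kappa s)$ are disjoint. By Lemma \ref{lem:point}, with probability at least $1-(1-c_0)^n$ we have $(x_i,t)\rsa(y_i,t+s)$ for some $i$. In that case $y\in\xi^x_u$.
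\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Fix $x$. Let $E_{n,y}$ be the event that $\xi^x_t\neq\varnothing$ and $y\in\xi^V_t\setminus\xi^x_t$ for some $t\in[n,n+1]$. At the first such time, choose a vertex of $\xi^x_t$. With conditional probability bounded below, there is no death mark at this vertex or at $y$, and no arrow into $y$, until time $n+1$. Lemma \ref{lem:couple} with $u=n+1$ therefore gives $\P(E_{n,y})\le Ce^{-c\sqrt n}$ for $y\in B_x(\beta n/3)$. By polynomial growth and the Borel--Cantelli lemma, only finitely many of these events occur. This proves the claim for $A=\{x\}$, with $\alpha=\beta/4$. The general case follows from Lemma \ref{lem:balls}(b), because $\xi^x_t\subseteq\xi^A_t\subseteq\xi^V_t$ for $x\in A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cc}]
Let $f$ depend only on the vertices of a finite set $\Lambda$. By Theorem \ref{thm:main}(2), it suffices to show that
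\begin{equation}\label{eq:indep}
\E[f(\xi^V_t);\,\tau^A=\infty]\xrightarrow{t\to\infty}\P[\tau^A=\infty]\int f\,d\bar\nu .
\end{equation}
Fix $s$. By duality, $\xi^V_t$ and $\{y:V\times\{s\}\rsa(y,t)\}$ differ in $\Lambda$ with probability at most $\#\Lambda\cdot\P[t-s<\tau^o\le t]$, which tends to zero. The second set is independent of $\cF_s$ and converges in law to $\bar\nu$. Hence \eqref{eq:indep} holds with $\{\tau^A>s\}$ in place of $\{\tau^A=\infty\}$, and we let $s\to\infty$.

In particular $\P[o\in\xi^o_n]\to\theta^2$, so with probability at least $\theta^2$ we have $o\in\xi^o_n$ for infinitely many $n$. Thus $\lambda_{\rm loc}=\lambda_c$. The statement on stationary distributions follows by integrating the convergence over $A$.
\end{proof}

\section{Steering infection paths}\label{s:steer}

\subsection{Steps between renewal points}

Let $V_0=\Gamma o$, and for each $y\in V_0$ fix $\gamma_y\in\Gamma$ with $\gamma_yo=y$. The Harris system \emph{seen from} $(y,t)\in V_0\times[0,\infty)$ is obtained by discarding the marks up to time $t$, shifting time by $-t$ and applying $\gamma_y^{-1}$. Write $\bar\P_x=\P[\,\cdot\mid\tau^x=\infty]$.

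A \emph{step from $x$} is a random point $(\cX,\cT)\in V_0\times[1,\infty)$, which is a function of the Harris system, such that under $\bar\P_x$:
\begin{enumerate}
\item[(S1)] $(x,0)\rsa(\cX,\cT)$;
\item[(S2)] the Harris system seen from $(\cX,\cT)$ is independent of $(\cX,\cT)$ and has law $\bar\P_o$;
\item[(S3)] $\cT+d(x,\cX)$ has a finite exponential moment.
\end{enumerate}
The \emph{increment} of a step from $o$ is $Y=(\rho(\cX),\cT)\in\g$. Its \emph{drift} is the mean of $\bar Y\in\g_1$ under $\bar\P_o$.

\begin{proposition}\label{prop:step}
There is a step from every vertex $x$, with a bound in (S3) that is uniform in $x$. Moreover, there are steps from $o$ whose drifts $w_1,\dots,w_m$ span $\g_1$.
\end{proposition}

This is our version of the steering step of \cite{mbv}, and is proved in Section \ref{s:renewal}. We refer to these $m$ steps as steps of type $1,\dots,m$.

By (S2), after one step we can take another in the Harris system seen from its endpoint, and so on. We call the successive endpoints \emph{renewal points}. The type of each step may be chosen as a function of the earlier renewal points. Given these points, its increment has the law belonging to that type. By \eqref{eq:equiv}, if steps with increments $Y_1,\dots,Y_n$ lead from $(y,s)$ to $(y',s')$, then
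\begin{equation}\label{eq:product}
(\rho(y'),s')=(\rho(y),s)\cdot Y_1\cdots Y_n .
\end{equation}
The following law of large numbers is proved in the Appendix.

\begin{lemma}\label{lem:lln}
Let $Y_1,Y_2,\dots$ be independent increments of type $i$. For every $\varepsilon>0$ there are $c,C>0$ such that
\[
\P\big[\|\Delta_{1/n}(Y_1\cdots Y_n)-w_i\|>\varepsilon\big]\le Ce^{-cn},\qquad n\ge1 .
\]
\end{lemma}

\subsection{Approaching a target: proof of Proposition \ref{prop:target}}

By Lemma \ref{lem:lln}, on a large scale we can approximate any displacement in the semigroup
\[
\Sigma=\{(t_1w_{i_1})*\dots*(t_nw_{i_n}):\ n\ge0,\ t_j>0,\ 1\le i_j\le m\}\subseteq\g .
\]
Krener's theorem \cite{krener} implies that, if $w_1,\dots,w_m$ generate the Lie algebra of a Lie group, then the semigroup generated by the elements $\exp(tw_i)$, $t\ge0$, has nonempty interior. Our $w_i$ span $\g_1$, so they generate the Lie algebra of $(\g,*)$. Hence $\Sigma$ has nonempty interior.

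The set $\Sigma$ is invariant under dilations, and its elements have nonnegative time coordinate. It therefore has an interior point of the form $p=(p_0,1)$. Since $\Delta_\omega p\to0$ as $\omega\to0$, we can fix $\omega\in(0,1)$ and a compact neighborhood $Q\subseteq\n\times(0,\infty)$ of $p$ such that
\begin{equation}\label{eq:Q}
a*(\Delta_\omega p)^{-1}\in\Sigma\qquad\text{for all }a\in Q .
\end{equation}

In the next lemma, $Z$ stands for the displacement that remains to be covered. The lemma reduces its scale by the factor $\omega$ and leaves it in a position where this can be repeated.

\begin{lemma}\label{lem:stage}
There are $c,C>0$ with the following property. For every $L\ge1$ and $Z\in\Delta_LQ$ there is a finite list of types such that the product $Y$ of independent increments of these types satisfies
\[
\P\big[Y^{-1}\cdot Z\notin\Delta_{\omega L}Q\big]\le Ce^{-cL}.
\]
\end{lemma}

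\begin{proof}
Fix $a\in Q$. By \eqref{eq:Q} we can write
\[
b:=a*(\Delta_\omega p)^{-1}=(t_1w_{i_1})*\dots*(t_nw_{i_n}).
\]
Then $b^{-1}*a=\Delta_\omega p$ is an interior point of $\Delta_\omega Q$. The products $\cdot_L$ converge to $*$ locally uniformly. So there are $\varepsilon>0$ and $L_0$, depending on $a$, such that
\begin{equation}\label{eq:robust}
(b_1\cdot_L\ldots\cdot_Lb_n)^{-1}\cdot_La'\in\Delta_\omega Q
\end{equation}
whenever $L\ge L_0$, $\|a'-a\|<\varepsilon$ and $\|b_j-t_jw_{i_j}\|<\varepsilon$ for all $j$.

Suppose that $a'=\Delta_{1/L}Z$ satisfies $\|a'-a\|<\varepsilon$. Take $\lfloor t_1L\rfloor$ increments of type $i_1$, then $\lfloor t_2L\rfloor$ of type $i_2$, and so on. Let $b_j$ be the image under $\Delta_{1/L}$ of the product of the $j$th group. By Lemma \ref{lem:lln}, with probability at least $1-Ce^{-cL}$ we have $\|b_j-t_jw_{i_j}\|<\varepsilon$ for all $j$. For $L\ge L_0$, \eqref{eq:robust} then says that $\Delta_{1/L}(Y^{-1}\cdot Z)\in\Delta_\omega Q$, as required. Finitely many of these neighborhoods of points $a$ cover $Q$, so the constants can be chosen uniformly. Bounded values of $L$ are handled by increasing $C$.
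\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:target}]
Since $N$ is cocompact and $\rho$ is onto, we can choose $z=z(x,t)$ with
\[
\rho(x)^{-1}\cdot\rho(z)=(\Delta_tp_0)\cdot b,\qquad|b|\le C.
\]
Let $x',z',\ell$ be as in the statement, with $\beta$ to be chosen. We may assume that $\ell$, and hence $t$, is large. By \eqref{eq:tail}, it suffices to prove that
\begin{equation}\label{eq:goal}
\bar\P_{x'}\big[\xi^{x'}_t\cap B_{z'}(\ell)=\varnothing\big]\le Ce^{-c\ell}.
\end{equation}
Define the \emph{gap} at a point $(y,s)$ to be $(\rho(y)^{-1}\cdot\rho(z'),\,t-s)\in\g$. By \eqref{eq:product}, steps whose increments have product $Y$ change the gap from $Z$ to $Y^{-1}\cdot Z$.

Take one step from $x'$, ending at $(x_0,t_0)$. With probability at least $1-Ce^{-c\beta t}$ we have $t_0+d(x',x_0)\le\beta t$. The spatial part of the gap at $(x_0,t_0)$ is
\[
\big(\rho(x_0)^{-1}\cdot\rho(x)\big)\cdot(\Delta_tp_0)\cdot b\cdot\big(\rho(z)^{-1}\cdot\rho(z')\big).
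\]
After we apply $\Delta_{1/t}$, the second factor becomes $p_0$. By \eqref{eq:qi}, each of the other three satisfies $|\cdot|\le C(\beta+1/t)$. The products $\cdot_t$ are equicontinuous on bounded sets. We can thus fix $\beta$ so small that, for large $t$, this gap lies in $\Delta_tQ$.

Let $\varepsilon\in(0,1)$ be a small constant, and let $J\ge0$ be the largest integer with $\omega^Jt\ge\varepsilon\ell$. Apply Lemma \ref{lem:stage} to the current gap successively with $L=t,\omega t,\dots,\omega^{J-1}t$. The probability that some application fails is at most
\[
\sum_{j\ge1}C\exp(-c\,\omega^{-j}\varepsilon\ell)\le Ce^{-c\varepsilon\ell}.
\]
If none fails, we arrive at a renewal point $(y,s)$ whose gap lies in $\Delta_{\omega^Jt}Q$. Since $\omega^Jt<\varepsilon\ell/\omega$, this implies
\[
0<t-s\le C\varepsilon\ell,\qquad d(y,z')\le C\varepsilon\ell+C,
\]
with $C$ independent of $\varepsilon$. We have $(x',0)\rsa(y,s)\rsa\infty$. So $\xi^{x'}_t$ contains a vertex within distance $\kappa(t-s)+M(y,s)$ of $y$. By (S2) and \eqref{eq:speed}, the probability that $M(y,s)\ge\ell/2$ is at most $Ce^{-\ell/2}/\theta$. For $\varepsilon$ small enough, \eqref{eq:goal} follows.
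\end{proof}

\section{Finite clusters and renewal points}\label{s:renewal}

It remains to prove Theorem \ref{thm:crit} and Proposition \ref{prop:step}. The theorem is the first ingredient of the proposition. The second is a search for a descendant that survives forever.

\subsection{Ingredient 1: The lifetime of a finite cluster}

In this subsection $G$ is any transitive graph with a height function $\pi$, the associated group is $\Gamma$, and $\theta>0$. We normalize $\pi$ so that $\pi(o)=0$ and $|\pi(x)-\pi(y)|\le1$ for neighbors $x,y$. Let $V_0=\Gamma o$, and choose $r_0$ so that every vertex is within distance $r_0$ of $V_0$. The map $\gamma\mapsto\pi(\gamma o)$ is a nonzero homomorphism, so $\pi$ is unbounded above and below on $V_0$.

We use seeds and a comparison with oriented percolation as in \cite{bg}, and a tilted frame as in \cite{bgray}. The position of a seed within a level set of $\pi$ will play no role. For $v\in\R$ put
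\[
h_v(x,t)=\pi(x)-vt .
\]
Given $r$, a point $(x,t)$ with $x\in V_0$ is a \emph{seed} of a process if all of $B_x(r)$ is infected at time $t$. The process \emph{restricted to} a space-time region uses only infection paths inside that region.

\begin{lemma}\label{lem:moves}
For every $\eta\in(0,1/2)$ there are $r,W,T>0$ and $v\in\R$ such that, for the process started from $B_o(r)$ and restricted to $\{|h_v|\le W\}$, each of the following events has probability at least $1-\eta$:
\begin{itemize}
\item[$(+)$] there is a seed $(x,t)$ with $t\le T$ and $h_v(x,t)\ge W/8$;
\item[$(-)$] there is a seed $(x,t)$ with $t\le T$ and $h_v(x,t)\le-W/8$;
\item[$(0_s)$] there is a seed at time $s$, where $s$ is any given number in $[T/4,T/2]$.
\end{itemize}
\end{lemma}

\begin{proof}
Call an event \emph{likely} if its probability is at least $1-\eta$. By Lemma \ref{lem:balls}, we can choose $r$ with $q(r)<\eta^3/4$, and then $s_0\ge1$ such that the unrestricted process $\xi=\xi^{B_o(r)}$ satisfies
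\begin{equation}\label{eq:top}
\P[\xi\text{ has no seed at time }s]<\eta^3/2,\qquad s\ge s_0 .
\end{equation}
Put $R=r+r_0$ and $b=R+\kappa+1$, and choose $m$ with $(1-p_R)^m<\eta^3/2$. Let $L\ge3mb$ and $|v|\le\kappa$. For the process restricted to $\{|h_v|\le3L\}$, define the increasing events
\begin{align*}
E^\pm_v(s)&=\{\text{there is a seed }(x,t)\text{ with }t\le s\text{ and }\pm h_v(x,t)\ge L\},\\
E^0_v(s)&=\{\text{there is a seed at time }s\}.
\end{align*}
Let $X_v(s)$ be the event that $|h_v(x,t)|\ge2L$ for some $t\le s$ and $x\in\xi_t$.

\emph{Step 1: reaching the side produces a seed.} We claim that
\begin{equation}\label{eq:side}
\P\big[X_v(s)\setminus\big(E^+_v(s+1)\cup E^-_v(s+1)\big)\big]<\eta^3/2 .
\end{equation}
For $1\le j\le m$, let $\sigma_j$ be the first time $t$ at which some $x\in\xi_t$ has $|h_v(x,t)|\ge L+3jb$, and let $x_j$ be such a vertex. Up to and including time $\sigma_j$, all infected points satisfy $|h_v|\le L+3jb+1$. Say that trial $j$ succeeds if $(x_j,\sigma_j)$ fills radius $R$. This trial uses the region $B_{x_j}(R)\times(\sigma_j,\sigma_j+1]$, on which $|h_v|$ is within $b$ of $L+3jb$. These regions are disjoint and lie in $\{L\le|h_v|\le3L\}$.

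Given $\cF_{\sigma_j}$, the first $j$ regions are known. By the strong Markov property, trial $j$ then succeeds with probability $p_R$, independently of the earlier trials, including any that have not yet ended. By induction,
\[
\P[\sigma_m<\infty\text{ and all }m\text{ trials fail}]\le(1-p_R)^m .
\]
On $X_v(s)$ we have $\sigma_m\le s$, and a successful trial implies $E^+_v(s+1)$ or $E^-_v(s+1)$. This proves \eqref{eq:side}.

If $X_v(s)$ fails, the restriction has no effect up to time $s$. So for $s\ge s_0$, \eqref{eq:top} and \eqref{eq:side} show that $E^0_v(s)$, $E^+_v(s+1)$ and $E^-_v(s+1)$ all fail with probability less than $\eta^3$. By the FKG inequality,
\begin{equation}\label{eq:three}
\text{for }s\ge s_0,\text{ at least one of }E^0_v(s),\ E^+_v(s+1),\ E^-_v(s+1)\text{ is likely.}
\end{equation}

\emph{Step 2: choice of the time scale.} Let $M^*=r+\max_{x\in B_o(r)}M(x,0)$. Every $y\in\xi_t$ satisfies $|\pi(y)|\le\kappa t+M^*$. By \eqref{eq:speed}, we can therefore fix $L$ so large that:
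\begin{itemize}
\item[(i)] neither $E^+_\kappa(s)$ nor $E^-_{-\kappa}(s)$ is likely, for any $s$;
\item[(ii)] neither $E^+_v(4s_0)$ nor $E^-_v(4s_0)$ is likely, for any $|v|\le\kappa$.
\end{itemize}
Every vertex $x$ is within a bounded distance of a vertex $y$ with $\pi(y)\ge\pi(x)+4L+\kappa$. Hence there is $c_L>0$ such that $\P[X_v(n)^c]\le q(r)+(1-c_L)^n$ for all integers $n\ge1$ and all $|v|\le\kappa$. Together with \eqref{eq:side} and the FKG inequality, this shows that
\[
T(v):=\min\{n\in\mathbb N:E^+_v(n)\text{ or }E^-_v(n)\text{ is likely}\}
\]
is at most some $T_{\max}<\infty$, uniformly in $|v|\le\kappa$. By (ii), $T(v)>4s_0$. For $s\in[T(v)/4,T(v)/2]$ we thus have $s\ge s_0$ and $s+1\le T(v)-1$, so $E^0_v(s)$ is likely by \eqref{eq:three}.

\emph{Step 3: choice of the tilt.} Take a finite grid from $-\kappa$ to $\kappa$ with mesh at most $1/T_{\max}$. Label a grid point $v$ with $+$ if $E^+_v(T(v))$ is likely, and with $-$ otherwise. In the second case $E^-_v(T(v))$ is likely. By (i), $-\kappa$ has label $+$ and $\kappa$ has label $-$. So there are adjacent grid points $v_+$ and $v_-$ with labels $+$ and $-$. Let $v$ be one of these two with the larger value of $T(\cdot)$, and put $T=T(v)$ and $W=4L$. Up to time $T$, the functions $h_{v_+}$ and $h_{v_-}$ differ by at most 1. Since $3L+1\le W$ and $L-1\ge W/8$, the likely events $E^+_{v_+}(T(v_+))$, $E^-_{v_-}(T(v_-))$ and $E^0_v(s)$ imply $(+)$, $(-)$ and $(0_s)$, respectively.
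\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Assume $\theta(\lambda)>0$. Apply Lemma \ref{lem:moves} with a small absolute constant $\eta$, and write $h=h_v$. By invariance under $\Gamma$ and time shifts, from any seed we can attempt a \emph{move} of kind $(+)$, $(-)$ or $(0_s)$. The move ends at the first time at which a seed of the required kind appears. It succeeds with conditional probability at least $1-\eta$ given the past. A successful move lasts at most $T$ and changes $h$ by at most $W$.

Suppose we have a seed at time $0$ with $|h-u|\le7W$, for some $u\in\R$. We try to produce a seed at time $60T$ with $|h-u|\le6W$, and give up if a move fails. As long as the time is less than $58T$, we make the move $(\pm)$ towards $u$ if $|h-u|>W$, and the move $(0_{T/2})$ otherwise. Each move of the first kind reduces $|h-u|$ by at least $W/8$. So after at most 48 moves we have $|h-u|\le W$. From then on $|h-u|\le2W$, and each move $(0_{T/2})$ is followed by at most 8 consecutive moves $(\pm)$. This phase ends at a time in $[58T,59T]$. We cover the remaining time by four equal moves $(0_s)$, after which $|h-u|\le6W$. The procedure uses fewer than 1100 moves, and only depends on marks in $\{|h-u|\le8W\}$ up to time $60T$.

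Start the process from $B_o(r)$. Let $I_n$ be the set of $j\in\Z$ for which there is a seed at time $60nT$ with $|h-jW|\le6W$. Then $0\in I_0$. For each $j\in I_n$, choose such a seed and run the procedure from it twice, with $u=(j-1)W$ and with $u=(j+1)W$. Call $(j,n)$ \emph{good} if both runs succeed, or if $j\notin I_n$. If $j\in I_n$ and $(j,n)$ is good, then $j\pm1\in I_{n+1}$. Given the past at time $60nT$, each $(j,n)$ is good with probability at least $1-2200\eta$, and these events are independent for sets of indices at distance greater than 18.

Fix $p_*<1$ so that independent oriented site percolation with parameter $p_*$ on $\Z\times\mathbb N$, with steps $(\pm1,1)$, has the following two properties. It survives with probability at least $1/2$, and it dies after level $n$ with probability at most $Ce^{-cn}$; see \cite{durrett}. By \cite{lss}, if $\eta$ is small enough, then the good sites of each level conditionally dominate a product measure of density $p_*$. Coupling one level at a time with the help of auxiliary randomness, we obtain an adapted oriented percolation process with parameter $p_*$, started from $\{0\}$ and contained in $(I_n)$.

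To prove \eqref{eq:tail}, we make successive \emph{attempts} as long as $\xi^o$ is alive. An attempt picks an infected vertex and waits one time unit. If this vertex fills radius $r+r_0$, we start the percolation process from the resulting seed. The attempt fails when the filling fails or the percolation process dies, and the next attempt starts at that moment. Given the past, an attempt fails with probability at most $1-p_{r+r_0}/2$, and it fails after a time longer than $t$ with probability at most $Ce^{-ct}$. Hence there are $\varepsilon>0$ and $\zeta<1$ such that its duration $D$ satisfies $\E[e^{\varepsilon D};D<\infty\mid\text{past}]\le\zeta$. On $\{\tau^o<\infty\}$ there are finitely many attempts, they all fail, and their total duration is at least $\tau^o$. So $\E[e^{\varepsilon\tau^o};\tau^o<\infty]\le\sum_{n\ge1}\zeta^n<\infty$, which gives \eqref{eq:tail}.

Finally, apply Lemma \ref{lem:moves} with $\eta/2$ in place of $\eta$. Almost surely, only finitely many arrows can be reached from $B_o(r)\times\{0\}$ by time $T$. If we thin the arrows to a rate $\lambda'<\lambda$ close enough to $\lambda$, all of them are retained with probability at least $1-\eta/2$. All the moves then have probability at least $1-\eta$ at rate $\lambda'$, and the comparison above gives $\theta(\lambda')>0$. We have shown that $\theta(\lambda)>0$ implies $\lambda>\lambda_c$. Hence $\theta(\lambda_c)=0$.
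\end{proof}

\subsection{Ingredient 2: Searching for a surviving descendant}

We return to the setting of Section \ref{s:steer}. Renewal constructions of the following kind appear in \cite{neuhauser,gm,mbv}.

Fix $x\in V$ and put $u_1=1$. Stage $n$ of the \emph{search} starts at time $u_n$ and runs as follows.
\begin{itemize}
\item If $\xi^x_{u_n}=\varnothing$, the search stops without output.
\item If $\xi^x_{u_n}$ is nonempty but does not meet $V_0$, we put $u_{n+1}=u_n+1$.
\item Otherwise we choose a \emph{candidate} $x_n\in\xi^x_{u_n}\cap V_0$. If $(x_n,u_n)\rsa\infty$, the search stops with output $(\cX,\cT)=(x_n,u_n)$. If not, $u_{n+1}$ is one plus the time at which the descendants of $(x_n,u_n)$ die out.
\end{itemize}
We set $u_n=\infty$ if stage $n$ is not reached. A \emph{rule} is a way of choosing the candidates so that $x_n$ is $\cF_{u_n}$-measurable. For every rule, the $u_n$ are stopping times. The \emph{default rule} takes the first available vertex in a fixed enumeration of $V_0$.

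\begin{lemma}\label{lem:search}
For every rule, the output of the search is a step from $x$. Moreover, there are $c,C>0$, independent of $x$ and of the rule, such that
\begin{equation}\label{eq:searchtail}
\P[\tau^x=\infty,\ \cT>t\mid\cF_1]\le Ce^{-ct}.
\end{equation}
\end{lemma}

\begin{proof}
A candidate survives with conditional probability $\theta$. From any nonempty configuration, some vertex of $V_0$ is infected one time unit later with probability bounded below. So, given $\cF_{u_n}$, the search stops at stage $n$ or $n+1$ with probability bounded below. Hence $\P[u_n<\infty\mid\cF_1]\le Ce^{-cn}$. In particular, up to a null set, there is an output exactly when $\tau^x=\infty$. By \eqref{eq:tail}, there are $\varepsilon>0$ and $K>1$ such that, on $\{u_n<\infty\}$,
\[
\E\big[e^{\varepsilon(u_{n+1}-u_n)};\,u_{n+1}<\infty\mid\cF_{u_n}\big]\le K .
\]
Therefore the left side of \eqref{eq:searchtail} is at most $Ce^{-cn}+nK^ne^{-\varepsilon(t-1)}$ for every $n$. Taking $n$ to be a small multiple of $t$ proves \eqref{eq:searchtail}.

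Property (S1) is clear. Property (S3) follows from \eqref{eq:searchtail} and \eqref{eq:speed}, because $d(x,\cX)\le\kappa\cT+M(x,0)$. For (S2), let $H'$ be the Harris system seen from $(\cX,\cT)$. By the strong Markov property at $u_n$, for measurable sets $S$ and $S'$,
\[
\P[\tau^x=\infty,\ (\cX,\cT)\in S,\ H'\in S']=\sum_{n\ge1}\P[x_n\text{ is defined},\ (x_n,u_n)\in S]\cdot\theta\cdot\bar\P_o(S').
\]
This product form gives (S2).
\end{proof}

\subsection{Combining the ingredients}

The drift comes from the two-branch argument of \cite{mbv}. When both branches of a bifurcation survive, the order in which we try them changes the outcome by their distance. When only one survives, the order has a bounded effect.

\begin{proof}[Proof of Proposition \ref{prop:step}]
The first claim is contained in Lemma \ref{lem:search}. Suppose that the drifts of the steps from $o$ given by all rules do not span $\g_1$. Then there are a linear map $\chi:\n_1\to\R$ and $v\in\R$, not both zero, such that, with $\pi(y)=\chi(\overline{\rho(y)})$,
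\begin{equation}\label{eq:null}
\E[\pi(\cX)-v\cT;\ \tau^o=\infty]=0\qquad\text{for every rule.}
\end{equation}
Since $\cT\ge1$, we must have $\chi\ne0$. By \eqref{eq:height}, $\pi$ is a height function. In particular it is Lipschitz, and for any $L>0$ there are $y_+,y_-\in V_0$ with $\pi(y_+)-\pi(y_-)\ge L$.

The \emph{bifurcation} event $\mathcal B=\{\xi^o_1=\{y_+,y_-\}\}$ belongs to $\cF_1$ and has positive probability. Consider two rules, $+$ and $-$. On $\mathcal B$, rule $\pm$ takes $y_\pm$ as its first candidate. All other choices follow the default rule. Let $(\cX_\pm,\cT_\pm)$ be the outputs and, on $\{\tau^o=\infty\}$, let
\[
U=\big(\pi(\cX_+)-v\cT_+\big)-\big(\pi(\cX_-)-v\cT_-\big).
\]
Outside $\mathcal B$ we have $U=0$. Let $A_\pm=\{(y_\pm,1)\rsa\infty\}$. These events are independent of $\mathcal B$, and on $\mathcal B$ survival is the event $A_+\cup A_-$.

On $\mathcal B\cap A_+\cap A_-$ the outputs are $(y_\pm,1)$, so $U\ge L$. By the FKG inequality, $\P(A_+\cap A_-)\ge\theta^2$.

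On $\mathcal B\cap A_+\cap A_-^c$, rule $+$ outputs $(y_+,1)$. The output of rule $-$ cannot descend from $(y_-,1)$, so it descends from $(y_+,1)$. Hence $|U|\le C(\cT_-+M(y_+,1))$. By \eqref{eq:searchtail} and \eqref{eq:speed},
\[
\E\big[|U|;\,A_+\cap A_-^c\mid\mathcal B\big]\le C_1,
\]
where $C_1$ does not depend on $L$ or on $y_\pm$. The same bound holds with $+$ and $-$ exchanged. Altogether,
\[
\E[U;\ \tau^o=\infty]\ge\P(\mathcal B)\,(L\theta^2-2C_1).
\]
This is positive for large $L$, which contradicts \eqref{eq:null}. So the drifts span $\g_1$, and finitely many of them already do.
\end{proof}

\section{Appendix}

Laws of large numbers on nilpotent groups are well known. We include a short proof of the form used above.

\begin{proof}[Proof of Lemma \ref{lem:lln}]
Write $w=w_i$. Let $K$ be a large integer. We may assume that $n$ is large compared with $K$. Split $Y_1\cdots Y_n$ into $K$ consecutive products $Z_1,\dots,Z_K$, each with $\lfloor n/K\rfloor$ or $\lceil n/K\rceil$ factors. By \eqref{eq:qi} and the triangle inequality in $G$, $|Z_j|$ is at most a constant times the sum of $|Y_l|+1$ over its factors. Also, $\bar Z_j$ is the sum of the $\bar Y_l$ over its factors. By (S3) and Cram\'er's theorem, outside an event whose probability is exponentially small in $n$ (for fixed $K$),
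\[
|Z_j|\le C_2\,\frac nK,\qquad\Big\|\bar Z_j-\frac nK\,w\Big\|\le\frac n{K^2}\qquad\text{for all }j .
\]
Here and below, numbered constants depend on neither $n$ nor $K$. On this event, the component of $\Delta_{1/n}Z_j$ in any layer $l\ge2$ has norm at most $(C_2/K)^l$. Hence
\[
\Delta_{1/n}Z_j=\frac wK+f_j,\qquad\|f_j\|\le\frac{C_3}{K^2}.
\]

Every nonlinear term of the Baker--Campbell--Hausdorff formula is a linear combination of iterated brackets whose innermost bracket is $[a,b]$. The brackets $[\cdot,\cdot]_n$ are uniformly bounded, so
\[
\|a\cdot_nb-a-b\|\le C_4\|[a,b]_n\|\qquad\text{whenever }\|a\|,\|b\|\le\|w\|+1 .
\]
Put $e_j=\Delta_{1/n}(Z_1\cdots Z_j)-jw/K$, with $e_0=0$. Apply the last bound with $a=jw/K+e_j$ and $b=w/K+f_{j+1}$, and use $[w,w]_n=0$. As long as $\|e_j\|\le1$, we get
\[
\|e_{j+1}\|\le\Big(1+\frac{C_5}K\Big)\|e_j\|+\frac{C_5}{K^2}.
\]
For large $K$, induction gives $\|e_j\|\le e^{C_5}/K$ for all $j\le K$. Choosing $K$ so that this is less than $\varepsilon$ completes the proof.
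\end{proof}

\end{document}
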